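# A universal diffusion approximation for limit order books with endogenous prices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive a diffusion approximation for the Cont–Stoikov–Talreja limit order book, in which orders are placed relative to the best quotes and prices are read off the book. As the order size $\varepsilon$ tends to zero, a book started from finitely many orders organizes itself into a critical state. Around this state, averaged prices and volumes fluctuate on the scale $\varepsilon^{1/4}$. The rescaled book converges to the unique solution of a continuum of reflected equations, coupled by a conservation law that is driven by one Brownian motion. The limit depends on the order flow only through three constants. Its volumes are non-negative and are not semimartingales: their Hölder exponent in time is exactly $3/4$.

## 1. Motivation and setup

In a limit order book (LOB) prices are determined by the standing orders, while new orders are placed relative to the current prices. A scaling limit should describe what this feedback produces at high frequency.

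Horst and Kreher [11] asked whether event-by-event LOB dynamics have an infinite dimensional diffusion limit when no extra noise is added. They obtained such limits for one-sided books in which price changes are separate events and placements balance cancellations by assumption. As they point out, their limiting volumes need not be positive, and their uniqueness results cover two special classes. Price changes are also prescribed separately in [3, 9, 14].

Existing limit theorems with endogenous prices concern a few queues [2, 4], a one-sided book [15], a fluid regime [8], or the price alone for a fixed order size and finitely many levels [1, 12]. The standard two-sided models are the Santa Fe model [18] and its extension by Cont, Stoikov and Talreja [5]. Their fluctuations for small orders have been studied by simulation and mean-field theory [18, 20], but to our knowledge no limit process has been identified. This paper identifies the limit and proves convergence. Volumes stay non-negative, the limit is unique, and no critical relation between the rates is imposed.

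### 1.1. The LOB dynamics

A book consists of finitely many sell orders (asks) and buy orders (bids). All orders have size $\varepsilon$ and real prices, and neither side is empty. The lowest ask $a$ exceeds the highest bid $b$, and $m=(a+b)/2$ is the mid price. The book is a Markov jump process with the following transitions.

- An ask is placed at $b+w$ at rate $\varepsilon^{-1}\Lambda^\varepsilon(dw)$. A bid is placed at $a-w$ at the same rate.
- On each side, a market order removes one order at the best quote at rate $\varepsilon^{-1}\mu$.
- An order at distance $w$ from the opposite best quote is cancelled at rate $\theta(w)$.

By convention, the last order on a side is never removed. The following assumption holds throughout.

**Assumption 1.1.** The function $\theta\ge0$ is bounded and continuous. There is a Lipschitz function $\lambda:[0,\infty)\to(0,\infty)$ with $0<\mu<\int_0^\infty\lambda<\infty$ such that the measures $\Lambda^\varepsilon$ on $(0,\infty)$ satisfy
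$$\sup_w\big|\Lambda^\varepsilon((0,w])-\Lambda(w)\big|=o(\varepsilon^{1/2}),\qquad \Lambda(w):=\int_0^{w\vee0}\lambda .$$

This covers continuous prices and all tick sizes of order $o(\varepsilon^{1/2})$. Let $Q^a_t(x)$ be the volume of asks with price at most $x$, and $Q^b_t(x)$ the volume of bids with price at least $x$. We fix a horizon $T>0$.

### 1.2. Preview of the main results

There are a unique length $L$ and a unique probability density $p$ on $[0,L]$ such that
$$\mu p(x)=\int_0^x\lambda(x-w)\,p(L-w)\,dw,\qquad 0\le x\le L. \tag{1.1}$$
We put
$$\delta=\varepsilon^{1/4},\qquad \kappa=\mu p(L),\qquad \nu=\int_0^L\theta p,\qquad \sigma^2=\frac{4\mu}{3p(L)^2}. \tag{1.2}$$
The quotes will oscillate rapidly in a *trading window* $[z,z+L]$, and volume will accumulate at its two edges. For a reference point $z$ we magnify these edges and integrate the price:
$$A^\varepsilon_t(x)=\frac{Q^a_t(z+L+\delta x)}{\delta},\qquad B^\varepsilon_t(x)=\frac{Q^b_t(z+\delta x)}{\delta},\qquad P^\varepsilon_t=\frac1\delta\int_0^t\Big(m_s-z-\frac L2\Big)ds. \tag{1.3}$$

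To describe the limit, let $A_0,B_0\ge 0$ be continuous, with $A_0$ non-decreasing and $B_0$ non-increasing. A continuous path $P$ with $P_0=0$ defines, for each $x\in\mathbb R$, two reflected paths
$$\begin{aligned}
A_t(x)&=A_0(x)+\kappa(xt-P_t)-\nu\int_0^tA_s(x)\,ds+\ell^a_t(x)\ \ge 0,\\
B_t(x)&=B_0(x)+\kappa(P_t-xt)-\nu\int_0^tB_s(x)\,ds+\ell^b_t(x)\ \ge 0.
\end{aligned} \tag{1.4}$$
Here $\ell^a(x)$ and $\ell^b(x)$ are continuous, non-decreasing and start at zero. They grow only when $A(x)$, respectively $B(x)$, vanishes. The path $P$ has no equation of its own. It is determined by a conservation law for the imbalance $\Phi_t(x)=\int_x^\infty B_t-\int_{-\infty}^xA_t$. With $f_{s,t}=f_t-f_s$, this law reads
$$\Phi_{s,t}(x)=X_{s,t}-\nu\int_s^t\Phi_r(x)\,dr+\int_x^\infty\ell^a_{s,t}(w)\,dw-\int_{-\infty}^x\ell^b_{s,t}(w)\,dw . \tag{1.5}$$

**Definition 1.2.** Let $X$ be continuous. The triple $(P,A,B)$ in (1.4) is a *solution with driver $X$* if $\int_0^\infty\sup_t\big(A_t(-y)+B_t(y)\big)dy<\infty$ and (1.5) holds for all $x$ and all $0<s\le t\le T$.

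For large $w$, $A(w)$ and $B(-w)$ are positive on $[s,T]$, so the last two integrals in (1.5) are finite. If neither $A_0$ nor $B_0$ vanishes identically, this is also true for $s=0$, and (1.5) extends to $s=0$. The *shift* $(P_t+\eta t,\,A_t(\cdot-\eta),\,B_t(\cdot-\eta))$ of a solution is a solution with the same driver. It corresponds to a change of reference point.

Our main result, Theorem 5.3, is that $(P^\varepsilon,A^\varepsilon,B^\varepsilon)$ converges to the solution with driver $\sigma W$, where $W$ is a Brownian motion. It covers books that start near the critical state. It also covers books that start from finitely many orders, in which case the limit starts from $A_0=B_0=0$ and is unique up to shifts.

Theorem 5.4 shows that $P$ has Hölder exponent $3/4$ at every time. The limiting volumes therefore solve no Itô equation of the type in [11]. The zero of $\Phi_t$, on the other hand, is a price whose volatility is inversely proportional to the depth of the book. The scale $\varepsilon^{1/4}$ is consistent with the long-time diffusion rate of order $\varepsilon^{0.5}$ reported in [18].

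Several ideas are borrowed. A window of this kind was found by Luckock [16] for order flow with fixed absolute prices, and was studied rigorously in [13, 19]. Linear functionals of the book with special weights are used by Swart [19]. Proposition 2.3 is inspired by the contraction argument of Harrison and Reiman [10]. The combination of monotonicity and translation invariance in Section 5.1 is in the spirit of [6].

### 1.3. Structure of the paper

Section 2 writes the book as a reflection problem and bounds the volume inside the window. Section 3 proves relative compactness for books that start near the critical state. Section 4 shows that a small book reaches this state by itself. Section 5 contains uniqueness, convergence, path properties and two examples. Two auxiliary lemmas are proved in the appendix.

### 1.4. Notation

We write $\langle f,g\rangle=\int_{\mathbb R} fg$. The positive constants $c,C$ do not depend on $\varepsilon$ and may change from line to line. The symbols $O_P$ and $o_P$ refer to $\varepsilon\to0$ and are uniform in time. The model is symmetric, so we often treat only the ask side. Weak convergence of (1.3) takes place in $C([0,T])\times D([0,T];L^2_{loc}(\mathbb R)^2)$.

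If $Z=f+\ell$ is the reflection of a path $f$ at zero, then Skorokhod's formula gives
$$Z_t=\max\Big(Z_s+f_{s,t},\ \sup_{s\le r\le t}f_{r,t}\Big). \tag{1.6}$$
Applied to $e^{\nu t}A_t$ and $e^{\nu t}B_t$, it shows that all functions in (1.4) are jointly continuous and monotone in $x$.

## 2. Fluctuations of the volume process

### 2.1. The trading window

Define
$$Sf(x)=\int_{-\infty}^x\lambda(x-w)f(w)\,dw,\qquad S^*f(x)=\int_x^\infty\lambda(w-x)f(w)\,dw.$$
We extend $p$ by zero and put $q=p(L-\cdot)$.

**Lemma 2.1.** *Exactly one pair $(L,p)$ solves (1.1). The density $p$ is Lipschitz on $[0,L]$ and positive on $(0,L]$. For $u=(u^a,u^b)\in L^1(\mathbb R)^2$ and $k(u)=\frac12\int(u^a-u^b)$,*
$$\|u-k(u)(p,-q)\|_{L^1(\mathbb R)}\le C\Big(\|\mu u^a+Su^b\|_{L^1[0,L]}+\|\mu u^b+S^*u^a\|_{L^1[0,L]}+\|u\|_{L^1(\mathbb R\setminus[0,L])}\Big).$$

Let $F^a(x)=\int_x^\infty p$ and $F^b(x)=\int_{-\infty}^xq$. Then $SF^b(x)=\mu+\int_L^xSq$, and
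$$\begin{aligned}
Sq&=\mu p, & \mu F^a+SF^b&=\mu &&\text{on }(-\infty,L],\\
S^*p&=\mu q, & \mu F^b+S^*F^a&=\mu &&\text{on }[0,\infty).
\end{aligned} \tag{2.1}$$
The function $Sq$ is locally Lipschitz, and $Sq(L)=\kappa$. A subscript $z$ denotes translation, as in $p_z=p(\cdot-z)$. We put
$$J=[-3,L+3],\qquad \lambda_*=\min_{[0,L+6]}\lambda,\qquad \lambda^*=\sup\lambda,$$
and fix $0<\eta_0\le(L\wedge1)/4$ such that $p\ge p(L)/2$ on $[L-\eta_0,L]$.

### 2.2. The volume dynamics

Call a time interval *regular* if both sides hold at least two orders on it, except possibly at its right endpoint. Put
$$Y^a_t(x)=\int_0^t1_{\{a_s>x\}}\,ds,\qquad Y^b_t(x)=\int_0^t1_{\{b_s<x\}}\,ds .$$
The process $Y^a(x)$ grows only when $Q^a(x)=0$, and $SY^b_t(x)=\int_0^t\Lambda(x-b_s)\,ds$. Compensating the jumps therefore gives, on regular intervals,
$$\begin{aligned}
Q^a_{s,t}&=-\mu(t-s)+\mu Y^a_{s,t}+SY^b_{s,t}-\Gamma^a_{s,t}+E^a_{s,t},\\
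Q^b_{s,t}&=-\mu(t-s)+\mu Y^b_{s,t}+S^*Y^a_{s,t}-\Gamma^b_{s,t}+E^b_{s,t}.
\end{aligned} \tag{2.2}$$
Here $\Gamma^a_t(x)=\int_0^t\int_{(-\infty,x]}\theta(w-b_s)\,Q^a_s(dw)\,ds$ accounts for cancellations, so that $0\le d\Gamma^a_t\le\|\theta\|_\infty Q^a_t\,dt$. The noise $E^a(x)$ is the sum of a martingale $M^a(x)$ and a drift whose rate is uniformly $o(\delta^2)$.

For $\gamma\in(1,3)$ we set
$$\beta=\frac1{1+\gamma},\qquad \alpha=1-2\beta\in(0,\tfrac12),$$
$$H(x)=\sup_{s\le t\le T}\frac{|E^a_{s,t}(x)|+|E^b_{s,t}(x)|}{\delta^2(t-s+\varepsilon)^\alpha},\qquad \mathcal H=\int_J(1+H^2).$$

**Lemma 2.2.** *If the total initial volume is bounded, then $\sup_{\varepsilon,x}\mathbb E H(x)^2<\infty$.*

The microscopic version of $\Phi$ is
$$\phi_t(z)=\langle q_z,Q^b_t\rangle-\langle p_z,Q^a_t\rangle=\varepsilon\sum_{\text{bids }w}F^b(w-z)-\varepsilon\sum_{\text{asks }w}F^a(w-z).$$
This function is continuous and non-increasing, and it changes sign. We call its smallest zero $z_t$ the *balance point*. Note that
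$$\phi_t(z)>0\ \Rightarrow\ b_t>z,\qquad \phi_t(z)<0\ \Rightarrow\ a_t<z+L. \tag{2.3}$$
Let $g(x)=\int_L^{x\vee L}Sq$. Integrating (2.2) against $p_z$ and $q_z$ and using (2.1) gives the exact conservation law
$$\phi_{s,t}(z)=\int_s^t\big[g(a_r-z)-g(z+L-b_r)\big]dr+\langle q_z,E^b_{s,t}-\Gamma^b_{s,t}\rangle-\langle p_z,E^a_{s,t}-\Gamma^a_{s,t}\rangle. \tag{2.4}$$
The integrand vanishes while both quotes lie in $[z,z+L]$.

This explains the scaling. The weights $F^a,F^b$ vanish linearly at the edges of the window. A displacement $\delta$ of the window thus changes $\phi$ by about $\delta^2$, and this must match a noise of size $\varepsilon^{1/2}$.

### 2.3. The volume inside the window

The next estimate is pathwise. It says that a lower bound on the best bid prevents asks from accumulating less than $L$ above that bound.

**Proposition 2.3.** *There are constants $c_1,C$ with the following property. Let $y\ge1$, $\eta=\delta y\le\eta_0$ and $V=[l,l+L-\eta]\subset J$. Let $[s_0,s_1]$ be regular, and suppose that $b_s\ge l$ and $\int_VQ^b_s\le c_1\eta^2$ for $s\in[s_0,s_1)$. Then*
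$$\sup_{s_0\le t\le s_1}Q^a_t(l+L-2\eta)\le\frac C\eta\int_VQ^a_{s_0}+C\mathcal H\,\delta y^{-\gamma}.$$

*Proof.* Put $z=l-\eta$, so that $V=[l,z+L]$. Let $S_Vf=S(1_Vf)$ and $S^*_Vf=S^*(1_Vf)$. All functions, norms and inner products in this proof are taken on $V$. Removing the interval $[z,l]$ from the integrals in (2.1) gives, with $c_0=\lambda_*p(L)/4$,
$$\begin{aligned}
\mu F^a_z+S_VF^b_z&\le\mu-c_0\eta^2, & \mu F^b_z+S_V^*F^a_z&=\mu,\\
S_Vq_z&\le\mu p_z-c_0\eta, & S_V^*p_z&=\mu q_z .
\end{aligned} \tag{2.5}$$
Define $c_1$ by $c_1\big(1+\Lambda(L)/\mu+\lambda^*\|\theta\|_\infty/\mu\big)=c_0$, and let $\zeta=c_1\eta^2$. With suprema over $s_0\le s\le t\le s_1$, define the non-negative functions
$$\begin{aligned}
\xi&=\varepsilon+\sup\big[|E^a_{s,t}|+|E^b_{s,t}|-\zeta(t-s)\big],\\
D^a&=\sup\big[\mu(t-s)F^a_z-\mu Y^a_{s,t}\big],\\
D^b&=\sup\big[\mu Y^b_{s,t}-(t-s)(\mu F^b_z+\zeta)-\Gamma^b_{s,t}\big].
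\end{aligned}$$
Both $D^a$ and $D^b$ are at most $\mu T$.

*Bids.* Fix $x\in V$ and $s\le t$. If $Q^b(x)$ has no zero in $[s,t]$, the bracket defining $D^b(x)$ is non-positive. Otherwise, the bracket does not decrease when $t$ is replaced by the supremum of these zeros. We may therefore assume that $Q^b_t(x)\le\varepsilon$. Insert
$$S^*Y^a_{s,t}\ge(t-s)S^*_VF^a_z-\mu^{-1}S_V^*D^a$$
into (2.2) and use (2.5). This gives
$$D^b\le\xi+\mu^{-1}S_V^*D^a. \tag{2.6}$$

*Asks.* Since $b\ge l$, we have $SY^b_{s,t}=S_VY^b_{s,t}$. We also have $S_V\Gamma^b_{s,t}\le\lambda^*\|\theta\|_\infty\zeta(t-s)$. Now (2.2), (2.5), the definition of $D^b$ and the choice of $c_1$ yield
$$Q^a_{s,t}+\mu(t-s)F^a_z-\mu Y^a_{s,t}\le\xi-\varepsilon+\mu^{-1}S_VD^b .$$
Let $s'$ be the supremum of the zeros of $Q^a(x)$ in $[s_0,s]$, or $s_0$ if there are none. Then $Y^a_{s',s}(x)=0$ and $Q^a_{s'}(x)\le Q^a_{s_0}(x)+\varepsilon$. Applying the last display on $[s',t]$ gives
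$$\max\Big(D^a,\ \sup_tQ^a_t\Big)\le Q^a_{s_0}+\xi+\mu^{-1}S_VD^b. \tag{2.7}$$

Integrate (2.6) against $q_z$ and (2.7) against $p_z$, and add. By (2.5), the terms $\langle q_z,D^b\rangle$ and $\langle p_z,D^a\rangle$ cancel. What remains is
$$\eta\|D^a\|_1\le C\|Q^a_{s_0}+\xi\|_1.$$
By (2.6), the same bound holds for $\eta\|D^b\|_1$, and hence for $\eta\|S_VD^b\|_\infty$. Averaging (2.7) over $[l+L-2\eta,\,l+L-\eta]$ gives
$$\sup_tQ^a_t(l+L-2\eta)\le C\eta^{-1}\|Q^a_{s_0}+\xi\|_1 .$$
Finally, Young's inequality gives $\xi\le C\delta^2H^{1/(1-\alpha)}y^{1-\gamma}+C\varepsilon$, and $\varepsilon\le\delta^2y^{1-\gamma}$. Thus $\|\xi\|_1\le C\mathcal H\delta^2y^{1-\gamma}$. ∎

## 3. Fluctuations of the price process

In this section the reference point is $z=0$. We put $u^a_t=Y^a_t-tF^a$ and $u^b_t=Y^b_t-tF^b$, so that $k(u_t)=\delta P^\varepsilon_t$. If $[0,t]$ is regular, the first line of (2.2) becomes
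$$Q^a_t(x)=Q^a_0(x)+t\int_L^xSq+\mu Y^a_t(x)+Su^b_t(x)-\Gamma^a_t(x)+E^a_t(x). \tag{3.1}$$
On $[0,L]$ the second and third terms on the right add up to $\mu u^a_t$. Lemma 2.1 therefore gives
$$\begin{aligned}
\|u_t-\delta P^\varepsilon_t(p,-q)\|_1\le{}& C\sum_{i=a,b}\int_0^L\big(Q^i_t+Q^i_0+\Gamma^i_t+|E^i_t|\big)\\
&+C\int_0^t\big((a_s-L)^++b_s^-\big)ds.
\end{aligned} \tag{3.2}$$
For the rest of the section we make the following assumption.

**Assumption 3.1 (deep initial book).** The initial books are deterministic and have bounded total volume. The profiles $A^\varepsilon_0,B^\varepsilon_0$ converge pointwise to continuous functions $A_0,B_0$, neither of which vanishes identically. For some $\gamma\in(1,3)$ and all $y\ge1$,
$$A^\varepsilon_0(-y)+B^\varepsilon_0(y)\le Cy^{-\gamma}.$$

An example is a book that is empty on $[0,L]$ and has constant positive densities next to this interval.

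### 3.1. Averaging of the quotes

Let
$$\mathcal N_t=A^\varepsilon_t(R)+B^\varepsilon_t(-R)+\int_{-\infty}^RA^\varepsilon_t+\int_{-R}^\infty B^\varepsilon_t,$$
where $R\ge1$ is so large that $A_0(R),B_0(-R)>0$. Let $K>\sup_\varepsilon\mathcal N_0$. Define $\tau$ as the first time at which
$$Q^a_t(L+\delta R)\le\varepsilon,\quad\text{or}\quad Q^b_t(-\delta R)\le\varepsilon,\quad\text{or}\quad\mathcal N_t>K,$$
capped at $T$. For small $\varepsilon$, the interval $[0,\tau]$ is regular. On it the quotes lie in $[-\delta R,L+\delta R]$, and $\mathcal N\le K+1$.

Apply Proposition 2.3 with $l=-\delta R$ and $\eta=\delta y/3$. This gives
$$\sup_{t\le\tau}\big(A^\varepsilon_t(-y)+B^\varepsilon_t(y)\big)\le C\mathcal Hy^{-\gamma}\qquad\text{for }y\ge y_0:=3R+3\sqrt{K/c_1}, \tag{3.3}$$
with $C$ independent of $R$ and $K$. The range $\delta y>3\eta_0$ follows by monotonicity, because the left side vanishes for $\delta y>L+\delta R$.

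**Lemma 3.2.** *On $[0,\tau]$ we have $P^\varepsilon=O_P(1)$ and $\|u_t-\delta P^\varepsilon_t(p,-q)\|_1=O_P(\delta^2)$. For every continuous $f$,*
$$\int_0^tf(a_s)\,ds=t\langle f,p\rangle+o_P(1),\qquad \int_0^tf(b_s)\,ds=t\langle f,q\rangle+o_P(1). \tag{3.4}$$

*Proof.* Subtract (2.2) at $L$ from (2.2) at $L+\delta R$, where $Y^a$ vanishes. This gives
$$\mu Y^a_\tau(L)\le Q^a_0(L+\delta R)+\lambda^*\delta RT+O_P(\delta^2)=O_P(\delta).$$
Hence $\int_0^\tau(a_s-L)^+ds\le\delta R\,Y^a_\tau(L)=O_P(\delta^2)$, and likewise for the bid. The other terms in (3.2) are $O_P(\delta^2)$ by the definition of $\tau$ and Lemma 2.2.

Consequently $Su^b_t=-\delta P^\varepsilon_t\,Sq+O_P(\delta^2)$, uniformly in space. At $x=L+\delta R$ all other terms of (3.1) are $O_P(\delta)$, so $P^\varepsilon=O_P(1)$. Thus $\|u_t\|_1=O_P(\delta)$. For smooth $f$ the first error in (3.4) equals $\langle f',u^a_t\rangle$. The general case follows by uniform approximation on $J$. ∎

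Define $\Phi^\varepsilon$ from $A^\varepsilon,B^\varepsilon$ as in Section 1.2, and put
$$\ell^{a,\varepsilon}_t(x)=\frac\mu\delta Y^a_t(L+\delta x),\qquad \ell^{b,\varepsilon}_t(x)=\frac\mu\delta Y^b_t(\delta x),\qquad X^\varepsilon_t=\frac{\langle q,M^b_t\rangle-\langle p,M^a_t\rangle}{\delta^2p(L)} .$$

**Proposition 3.3.** *On $[0,\tau]$ the processes $P^\varepsilon$ are asymptotically equicontinuous in probability. For fixed $x$, the rescaled processes satisfy the following equations up to an error $o_P(1)$:*

- *the first line of (1.4), if $x\le R$;*
- *the second line of (1.4), if $x\ge-R$;*
- *equation (1.5) with $s=0$, if $|x|\le R$.*

*Proof.* Write $\hat\Gamma_t(x)=\delta^{-1}\Gamma^a_t(L+\delta x)$. By (3.1) and Lemma 3.2,
$$A^\varepsilon_t(x)=A^\varepsilon_0(x)+\kappa(xt-P^\varepsilon_t)-\hat\Gamma_t(x)+\ell^{a,\varepsilon}_t(x)+O_P(\delta). \tag{3.5}$$
Take increments at $x=-y$ and drop the non-negative increment of $\ell^{a,\varepsilon}$. Do the same for the bids at $x=y$. By (3.3), for each $y\ge y_0$,
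$$|P^\varepsilon_{s,t}|\le y(t-s)+C\mathcal Hy^{-\gamma}+o_P(1). \tag{3.6}$$
This proves the equicontinuity of $P^\varepsilon$. That of $A^\varepsilon(x)$ follows from (3.5) and (1.6).

The continuity of $\theta$ and (3.3) give
$$\hat\Gamma_t(x)=\int_0^t\theta(L-b_s)A^\varepsilon_s(x)\,ds+o_P(1).$$
Approximate $A^\varepsilon(x)$ by step functions of time and apply (3.4). Since $\langle\theta(L-\cdot),q\rangle=\nu$, we obtain $\hat\Gamma_t(x)=\nu\int_0^tA^\varepsilon_s(x)\,ds+o_P(1)$. This proves the claim about (1.4).

Next divide (2.4) at $z=\delta x$ by $\delta^2p(L)$. We have
$$\frac{\langle p_z,Q^a_t\rangle}{\delta^2p(L)}=\int_{-\infty}^x\frac{p(L+\delta(w-x))}{p(L)}A^\varepsilon_t(w)\,dw,$$
$$\frac{\int_0^tg(a_s-z)\,ds}{\delta^2p(L)}=\int_x^R\frac{Sq(L+\delta(w-x))}{\kappa}\,\ell^{a,\varepsilon}_t(w)\,dw .$$
The cancellation term has the first form, with $\hat\Gamma$ in place of $A^\varepsilon$. Both quotients in the integrands are bounded and tend to $1$. Dominated convergence applies by (3.3), the bound on $\mathcal N$, and the bound $\ell^{a,\varepsilon}(x)=O_P(1)$ from (3.5). In the noise term we may replace $p_z$ by $p$, because
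$$\delta^{-2}|\langle p_z-p,E^a_t\rangle|\le C\mathcal H^{1/2}\|p_z-p\|_2=o_P(1).$$
We may also replace $E^a$ by $M^a$. This yields (1.5). ∎

### 3.2. Relative compactness

**Lemma 3.4.** $\displaystyle\lim_{R\to\infty}\limsup_{K\to\infty}\limsup_{\varepsilon\to0}\mathbb P(\tau<T)=0$.

*Proof.* Add (3.5) at $R$ to its bid version at $-R$. The reflection terms vanish and $P^\varepsilon$ cancels. Hence $A^\varepsilon_\tau(R)+B^\varepsilon_\tau(-R)\le C_R+o_P(1)$, with $C_R$ independent of $K$. By (3.3),
$$\mathcal N_\tau\le C_R(1+R+y_0)+C\mathcal H+o_P(1).$$
Since $y_0=O(\sqrt K)$, we get $\limsup_\varepsilon\mathbb P(\mathcal N_\tau>K)\to0$ as $K\to\infty$.

In (1.5) at $x=R$, the term with $\ell^{a,\varepsilon}$ vanishes, and the term with $\ell^{b,\varepsilon}$ is non-increasing in time. Variation of constants gives
$$\Phi^\varepsilon_\tau(R)\le e^{-\nu\tau}\Phi_0(R)+2\sup_t|X^\varepsilon_t|+o_P(1).$$
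Here $\Phi_0(R)\to-\infty$ as $R\to\infty$, and $\mathbb E\sup_t|X^\varepsilon_t|\le C$. On the other hand, $Q^a_\tau(L+\delta R)\le\varepsilon$ implies $\Phi^\varepsilon_\tau(R)\ge-C\delta^2$. For large $R$ this event therefore has asymptotic probability at most $C/|\Phi_0(R)|$, whatever $K$ is. The bid side is symmetric. ∎

**Theorem 3.5.** *Under Assumption 3.1 the family $(P^\varepsilon,A^\varepsilon,B^\varepsilon)$ is relatively compact as $\varepsilon\to0$. Every limit point is a solution with driver $\sigma W$, where $W$ is a standard Brownian motion. It satisfies almost surely*
$$\sup_t\big(A_t(-y)+B_t(y)\big)=O(y^{-\gamma}),\qquad y\to\infty. \tag{3.7}$$

*Proof.* By Lemma 3.4, the conclusions of Lemma 3.2 and Proposition 3.3 hold on $[0,T]$ and for every $x$.

The martingale $X^\varepsilon$ has jumps of size $O(\delta^2)$. Up to $o_P(1)$, the ask side contributes
$$\frac1{p(L)^2}\int_0^t\Big(\int_0^\infty F^a(b_s+w)^2\lambda(w)\,dw+\mu F^a(a_s)^2\Big)ds$$
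to its predictable quadratic variation. Cancellations are negligible here because $Q^a(L)=O_P(\delta)$. By (3.4) and (2.1), each of the two terms in the integrand averages to $\mu\int(F^a)^2p=\mu/3$. The bid side contributes the same amount, so $\langle X^\varepsilon\rangle_t\to\sigma^2t$ in probability. The martingale central limit theorem [7, Theorem 7.1.4] gives $X^\varepsilon\Rightarrow\sigma W$.

Take a subsequence along which $(P^\varepsilon,X^\varepsilon,\mathcal H)$ converges in law. The reflection map is Lipschitz. By Proposition 3.3 and Gronwall's lemma, $A^\varepsilon,B^\varepsilon,\ell^{a,\varepsilon},\ell^{b,\varepsilon}$ therefore converge jointly with it, for each $x$ and uniformly in time, to the functions defined by (1.4). By monotonicity the convergence is locally uniform in $x$.

On $\{\tau=T\}$ the bound (3.3) holds, and the reflection terms in (1.5) are integrated over bounded intervals only. We may thus pass to the limit in (1.5), and (3.7) follows as well. ∎

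## 4. Formation of the trading window

**Assumption 4.1 (small initial book).** The number of initial orders and their prices are bounded uniformly in $\varepsilon$.

We show that such a book becomes deep immediately. For a price interval $I$, put
$$\mathcal E_t(I)=\varepsilon+\sup_{s\le r\le t}\ \sum_{i=a,b}\int_I\big(|E^i_{s,r}|+\Gamma^i_{s,r}\big).$$

**Lemma 4.2.** *There are constants $c_2,C_2$ such that the following holds whenever $[0,t]$ is regular.*

(i) *If $s\le t$ and $|\phi_s(z)|>C_2\,\mathcal E_t([z,z+L])$, then $\phi(z)$ keeps its strict sign on $[s,t]$.*

(ii) *If the quotes stay in $J$ on $[0,t]$, $0<\eta\le\eta_0$ and $I=[z,z+L+\eta]\subset J$, then*
$$\phi_t(z)-\phi_t(z+\eta)\ge c_2\eta^2t-C_2\,\mathcal E_t(I).$$

*Proof.* (i) By (2.3), the integrand in (2.4) is non-negative while $\phi(z)>0$ and non-positive while $\phi(z)<0$. The remaining terms are bounded by $\|p\|_\infty\mathcal E_t([z,z+L])$.

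(ii) Write $\Delta$ for the left side, and let $w=z+L+\eta/4$. The integrand in (2.4) is non-increasing in $z$. If $a_r>w$, it drops by at least $\lambda_*\eta/4$ between $z$ and $z+\eta$. Hence
$$\Delta\ge c\,\eta\,Y^a_t(w)-C\mathcal E_t(I).$$
Next, every order contributes a non-negative amount to $\Delta$. An ask in $(w,w+\eta/2]$ contributes at least $\varepsilon p(L)\eta/8$. Using (2.2), and the fact that $b_r<w$ whenever $a_r\le w$, we obtain
$$C\Delta\ge\int_w^{w+\eta/4}\big(Q^a_t(x+\eta/4)-Q^a_t(x)\big)dx\ge c\,\eta^2t-C\eta\,Y^a_t(w)-C\mathcal E_t(I).$$
A positive combination of the two inequalities eliminates $Y^a_t(w)$. ∎

### 4.1. Trapping

Let $v_t$ be the total volume of the book, and fix $\gamma\in(1,3)$.

**Lemma 4.3.** *Let Assumption 4.1 hold and let $\varrho>0$. There are constants $H_0$ and $0<t_*\le T\wedge1$, and a stopping time $\tau_*=O_P(\varepsilon)$ preceded by $O_P(1)$ events, with the following property. Move the origin of time to $\tau_*$ and the origin of prices to $z_{\tau_*}$. Then, for small $\varepsilon$, with probability at least $1-\varrho$, the interval $[0,t_*]$ is regular and*
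$$\mathcal H\le H_0,\qquad v_t\le H_0(t+\varepsilon),\qquad \phi_t(-2)>0>\phi_t(2)\qquad(t\le t_*). \tag{4.1}$$

*Proof.* For an integer $N$, let $\tau_*$ be the first time at which $\phi_t(z_t-1)\ge N\varepsilon$ and $\phi_t(z_t+1)\le-N\varepsilon$.

Such a state can be reached from any book as follows. First, an ask arrives within distance $L/2$ of the best bid. The spread is then less than $L$, so $\phi$ has a unique zero $z$, and $z<b<a<z+L$. Next, $\lceil N/F^a(L-\frac12)\rceil$ asks arrive in $(z+L,z+L+\frac12)$, and equally many bids arrive in $(z-\frac12,z)$. These orders change neither the quotes nor $\phi(z)$, and they produce the two required inequalities.

While $v\le1$, the probability of this sequence of events is bounded below uniformly in the book and in small $\varepsilon$. Hence $O_P(1)$ events precede $\tau_*$, and $\tau_*=O_P(\varepsilon)$.

Move the origins. Outside an event of probability $\varrho/4$ we have $v_0\le N_1\varepsilon$ for a constant $N_1$, and we condition on such a book.

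Each side starts with at least $N$ orders. Since $\int\lambda>\mu$, its number of orders has a uniform upward bias while it is below $c/\varepsilon$. By the gambler's ruin estimate, $[0,T]$ fails to be regular with probability at most $Ce^{-cN}+o(1)$. Lemma 2.2 and the law of large numbers for the arrivals give the first two bounds in (4.1) outside an event of probability $\varrho/4$, if $H_0$ is large.

For $t\ge\varepsilon$, Doob's inequality gives $\mathbb E\,\mathcal E_t(J)\le C(\sqrt{\varepsilon t}+t^2+N_1\varepsilon t)$. Put $s_k=2^kN\varepsilon$, and define $\eta^{(k)}>0$ by
$$c_2(\eta^{(k)})^2s_k=3C_2\,\mathcal E_{s_{k+1}}(J).$$
Take $t_*\le T/2$. By Markov's inequality, the conditions
$$C_2\,\mathcal E_{s_0}(J)<N\varepsilon,\qquad \sum_{k:\,s_k\le t_*}\eta^{(k)}\le\eta_0$$
fail with probability at most $C(N^{-1/4}+t_*^{1/2})+o(1)$.

Suppose that they hold, and let $d_k=1+\sum_{j<k}\eta^{(j)}\le2$. We claim that $\phi(-d_k)>0>\phi(d_k)$ on $[0,s_k]$. For $k=0$ this is Lemma 4.2(i). If it holds for $k$, then the quotes stay in $J$ on $[0,s_k]$ by (2.3). Lemma 4.2(ii) then gives $\pm\phi_{s_k}(\mp d_{k+1})>C_2\,\mathcal E_{s_{k+1}}(J)$, and Lemma 4.2(i) gives the claim for $k+1$.

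It remains to choose $N$ large and $t_*$ small. ∎

### 4.2. Contraction to the critical state

**Proposition 4.4.** *There are constants $t_1\in(0,t_*]$ and $C$ such that the following holds on the event of Lemma 4.3, for small $\varepsilon$ and with reference point $z^*=z_{t_1}$.*

(a) *$A^\varepsilon_t(-y)+B^\varepsilon_t(y)\le Cy^{-\gamma}$ for $y>0$ and $t\le t_1$.*

(b) *$|z_t-z^*|+(a_t-z^*-L)^++(b_t-z^*)^-\le C\delta t^{-\beta}$ for $0<t\le t_1$.*

(c) *$A^\varepsilon_s(t^{-\beta})+B^\varepsilon_s(-t^{-\beta})+|P^\varepsilon_s|\le C(t^{1-\beta}+\delta^{1/2})$ for $\varepsilon\le t\le t_1$ and $s\le t$.*

(d) *For each fixed $t\in(0,t_1]$ there is a constant $C_t$ with $A^\varepsilon_t(C_t)\wedge B^\varepsilon_t(-C_t)\ge1/C_t$.*

*Proof.* We use a self-improving bound. Suppose that $\Xi\ge1$ satisfies
$$A^\varepsilon_t(-y)+B^\varepsilon_t(y)\le\Xi^{1+\gamma}y^{-\gamma}\qquad(y>0,\ t\le t_1). \tag{4.2}$$
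For fixed $\varepsilon$ this holds when $\Xi$ is large, since the left side is bounded and vanishes for $\delta y>L+6$. Let $\vartheta\in(0,\frac12)$, and assume that
$$\Xi^{-2}+t_1\le c_3\vartheta^2 \tag{4.3}$$
for a sufficiently small $c_3\le1$. In Steps 1–3 the constants, including $c_3$, may depend on $H_0$ and $\gamma$. They do not depend on $\Xi$, $\vartheta$ or $t_1$. Put
$$y_t=\Xi t^{-\beta},\qquad U_t(y)=\int_{-\infty}^yA^\varepsilon_t+\int_{-y}^\infty B^\varepsilon_t .$$

*Step 1: volumes.* By (2.2), for $h>0$,
$$Q^a_s(x)-Q^a_s(x-h)\le v_0+\lambda^*hs+|E^a_s(x)|+|E^a_s(x-h)|.$$
If $\delta y\le\eta_0$, take $h=2\delta y$ and integrate over $|x-z^*-L|\le\delta y$. Together with the bid side, this gives
$$U_s(y)\le2U_s(-y)+Cy^2(s+\varepsilon)+C(s+\varepsilon)^\alpha .$$
If $\delta y>\eta_0$, the same bound follows from $v_s\le H_0(s+\varepsilon)$. Now use (4.2), $\Xi^{1+\gamma}=t\,y_t^{1+\gamma}$ and $t^\alpha=\Xi^{-2}y_t^2t$. For $\varepsilon\le t\le t_1$ we obtain
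$$\sup_{s\le t}U_s(y)\le Cy^2t\qquad(y\ge y_t). \tag{4.4}$$
This bounds the cancellations, so that
$$\mathcal E_t\big([z^*-2\delta y_t,\ z^*+L+2\delta y_t]\cap J\big)\le C\delta^2y_t^2t\,(\Xi^{-2}+t_1). \tag{4.5}$$

*Step 2: position of the window.* Let $t=2^{-k}t_1$ with $k\ge1$ and $\delta\vartheta y_t\le\eta_0$. Since $\vartheta\Xi\ge1$, we have $t\ge\varepsilon$. We claim that
$$\phi_r(z^*-\delta\vartheta y_t)>0>\phi_r(z^*+\delta\vartheta y_t)\qquad(t\le r\le t_1). \tag{4.6}$$
We use induction on $k$, so only $r\in[t,2t]$ needs attention. Let $z'=z^*-\delta\vartheta y_{2t}$. Then $\phi_{2t}(z')\ge0$, by the induction hypothesis or, for $k=1$, by the definition of $z^*$.

Suppose that the first inequality in (4.6) fails at $r$. Apply Lemma 4.2(ii) with $\eta=(1-2^{-\beta})\delta\vartheta y_t$. By (4.3) and (4.5) we get
$$\phi_r(z')<-C_2\,\mathcal E_{2t}([z',z'+L]).$$
Lemma 4.2(i) then gives $\phi_{2t}(z')<0$, a contradiction. The second inequality is symmetric.

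*Step 3: improvement.* Let $0<y\le\eta_0/\delta$. If $y<2\vartheta y_{t_1}$, put $t=t_1$. Otherwise choose $t=2^{-k}t_1$, $k\ge1$, with $\vartheta y_t\le y<2\vartheta y_t$. In both cases (4.4) gives
$$\sup_{s\le t}U_s(-2y)\le Cy_t^2t=C\,\Xi^{1+\gamma}y_t^{1-\gamma}\le C\vartheta^{\gamma-1}\Xi^{1+\gamma}y^{1-\gamma}.$$
For $s\le t$ we use $A^\varepsilon_s(-3y)\le y^{-1}U_s(-2y)$.

If $t<t_1$, we apply Proposition 2.3 on $[t,t_1]$, with $l=z^*-\delta y$ and $\eta=\delta y$. The condition $b\ge l$ follows from (4.6). The condition on the bid volume follows from (4.3), because $U_s(y)\le U_s(y/\vartheta)\le Cy^2t_1/\vartheta^2$. Altogether,
$$\sup_{s\le t_1}\big(A^\varepsilon_s(-3y)+B^\varepsilon_s(3y)\big)\le C\big(\vartheta^{\gamma-1}\Xi^{1+\gamma}+1\big)(3y)^{-\gamma}.$$
As in (3.3), monotonicity extends this to all $y>0$, with a larger $C$.

Now fix $\vartheta$ small, then $\Xi_0$ large and $t_1$ small. We can do this so that, for every $\Xi\ge\Xi_0$, (4.3) holds and (4.2) implies (4.2) with $\Xi/2$ in place of $\Xi$. Descending from $\Xi=2^n\Xi_0$ with $n$ large, we obtain (4.2) and (4.4)–(4.6) for $\Xi=\Xi_0$.

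*Step 4: conclusions.* Part (a) is (4.2). Part (b) follows from (4.6) and (2.3). For the early times not covered by (4.6), it follows from (4.1).

The volume bounds in (c) follow from (4.4) and $A^\varepsilon_s(y)\le y^{-1}U_s(2y)$ with $y=y_t$. For the price, translate so that $z^*=0$. By (3.2), (4.4) and (b),
$$\|u_s-\delta P^\varepsilon_s(p,-q)\|_1\le C\delta(t^{1-\beta}+\delta).$$
For $x\in[L,L+\delta]$, equation (3.1) gives $Su^b_s(x)\le Q^a_s(x)+\Gamma^a_s(x)+|E^a_s(x)|$. By the Cauchy–Schwarz inequality, the average of $|E^a_s|$ over this interval is at most $C\delta^{3/2}$. Hence $-P^\varepsilon_s\le C(t^{1-\beta}+\delta^{1/2})$. The bid side gives the opposite bound.

For (d), note that $|z_t-z^*|\le\delta y_t$ by (4.6). Lemma 4.2(ii) and (4.5) give $\phi_t(z_t+\delta y_t)\le-c\,\delta^2y_t^2t$. Thus $\int_{-\infty}^{2y_t}A^\varepsilon_t\ge c\,y_t^2t$. Together with (a), this bounds $A^\varepsilon_t(2y_t)$ from below. ∎

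## 5. Convergence of the state process

### 5.1. Uniqueness

This subsection is deterministic. We fix a continuous driver $X$ that is not constant on any interval $[0,t]$ with $t>0$.

We may assume that $\kappa=1$ and $\nu=0$. To see this, multiply $A$ and $B$ by $e^{\nu t}/\kappa$. Replace $P$ by $\int e^{\nu s}dP_s$ and $X$ by $\kappa^{-1}\int e^{\nu s}dX_s$, both defined by parts. Then use $\int_0^te^{\nu s}ds$ as the new time. This transformation commutes with shifts.

Every solution satisfies
$$A_t(x)+B_t(x)>0\qquad(t>0,\ x\in\mathbb R). \tag{5.1}$$
Indeed, $A+B=A_0+B_0+\ell^a+\ell^b$. If this vanished at $(t,x)$, then $A(x),B(x),\ell^a(x),\ell^b(x)$ would all vanish on $[0,t]$. By monotonicity in $x$, (1.5) would then force $X$ to be constant there.

**Lemma 5.1.** *Let $(P,A,B)$ and $(\tilde P,\tilde A,\tilde B)$ be solutions with driver $X$, and suppose that $\tilde A_r\le A_r$ and $\tilde B_r\ge B_r$ for some $r$. If $r=0$, suppose also that $A_0+\tilde B_0>0$ and that none of the four initial profiles vanishes identically. Then $D=\tilde P-P$ is non-decreasing on $[r,T]$.*

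*Proof.* Put $G^a=A-\tilde A$ and $G^b=\tilde B-B$. Each is a difference of two reflected paths whose inputs differ by $D$. Formula (1.6) gives two facts for $G\in\{G^a,G^b\}$, $s\le t$ and $G_s\ge0$:
$$D_t=\max_{[s,t]}D\ \Rightarrow\ G_t\ge0,\qquad\quad D_t=\min_{[s,t]}D\ \Rightarrow\ G_t\le G_s. \tag{5.2}$$

Let $r_0$ be the largest time such that $D$ is non-decreasing on $[r,r_0]$, and suppose that $r_0<T$. Then $G^a_{r_0},G^b_{r_0}\ge0$. The open sets $\{A_{r_0}>0\}$ and $\{\tilde B_{r_0}>0\}$ are non-empty. They cover $\mathbb R$, by (5.1) or by assumption, so they intersect. By continuity and monotonicity there are $x_1<x_2$ and $r_1>r_0$ such that
$$A>0\ \text{ on }[r_0,r_1]\times[x_1,\infty),\qquad \tilde B>0\ \text{ on }[r_0,r_1]\times(-\infty,x_2].$$

Choose $s<t$ in $[r_0,r_1]$ so that $d=D_s-D_t$ is maximal. Then $d>0$, $D_s=\max_{[r_0,s]}D$ and $D_t=\min_{[s,t]}D$. By (5.2), $G^a_{s,t}\le0$ and $G^b_{s,t}\le0$. Subtracting the two conservation laws at $x_1$ gives
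$$\int_{x_1}^\infty\big(G^b+\ell^a-\tilde\ell^a\big)_{s,t}+\int_{-\infty}^{x_1}\big(G^a+\tilde\ell^b-\ell^b\big)_{s,t}=0.$$
We have $\ell^a_{s,t}=0$ on $[x_1,\infty)$ and $\tilde\ell^b_{s,t}=0$ on $(-\infty,x_2]$. Both integrands are therefore non-positive. On $[x_1,x_2]$ we even have $G^b_{s,t}=-d-\ell^b_{s,t}<0$. This is a contradiction. ∎

**Theorem 5.2.**

(i) *Suppose that neither $A_0$ nor $B_0$ vanishes identically, and that $A_0+B_0$ has at most one zero. Then there is at most one solution with driver $X$.*

(ii) *If $A_0=B_0=0$, any two solutions with driver $X$ are shifts of each other.*

*Proof.* Let $P$ and $P'$ belong to two solutions, and let $\tilde P_t=P'_t+\eta t$ belong to a shift of the second.

(i) For $\eta>0$ the initial profiles are ordered as in Lemma 5.1. Moreover $A_0(x)+B_0(x-\eta)>0$, since otherwise $A_0+B_0$ would vanish on $[x-\eta,x]$. Hence $P'_t+\eta t\ge P_t$. Let $\eta\to0$ and exchange the two solutions.

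(ii) Choose $\eta$ so that $D=\tilde P-P$ vanishes at $T$. On each interval $[0,T/n]$, $D$ attains its maximum or its minimum at some time $r_n>0$. After exchanging the solutions if necessary, it is the maximum for infinitely many $n$. All initial profiles are zero, so by (5.2) the two solutions are ordered at these times. By Lemma 5.1, $D$ is non-decreasing on each $[r_n,T]$, and hence on $[0,T]$. Since $D_0=D_T=0$, we conclude that $D=0$. ∎

### 5.2. Weak convergence

**Theorem 5.3.** *Let Assumption 1.1 hold, let $\kappa,\nu,\sigma$ be given by (1.2), and let $W$ be a standard Brownian motion.*

(i) *Let Assumption 3.1 hold, and let $A_0+B_0$ have at most one zero. Then almost surely there is exactly one solution $(P,A,B)$ with driver $\sigma W$. With reference point $0$,*
$$(P^\varepsilon,A^\varepsilon,B^\varepsilon)\Rightarrow(P,A,B).$$

(ii) *Almost surely there is exactly one solution $(P,A,B)$ with driver $\sigma W$ such that $A_0=B_0=0$ and $P_T=0$. Under Assumption 4.1, and with reference point $\bar z=\frac1T\int_0^Tm_s\,ds-\frac L2$,*
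$$(P^\varepsilon,A^\varepsilon,B^\varepsilon)\Rightarrow(P,A,B).$$
*This limit satisfies (3.7) for every $\gamma<3$.*

*In both cases the limit is a measurable function of $W$.*

*Proof.* It suffices to show that the family is relatively compact and that its limit points are solutions of the stated kind. Any two limit points can then be coupled so that they have the same driver and are conditionally independent given it. By Theorem 5.2 they coincide. This gives existence, measurability and convergence. In case (i), Theorem 3.5 completes the proof.

For (ii), fix $\gamma\in(1,3)$ and $\varrho>0$, and use the origins of Lemma 4.3. The $O_P(1)$ events before $\tau_*$ occur within distance $O_P(1)$ of the new origin, so that period contributes $o_P(1)$ to (1.3). The time shift by $\tau_*=o_P(1)$ is harmless because the limits below are continuous.

Cover $J$ by $O(\delta^{-2})$ intervals of length $\delta^2$. The number of arrivals in each is dominated by a Poisson variable with mean $C\delta^{-2}$. With probability tending to one, none of these intervals receives a volume above $2C\delta^2$.

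Fix $t_0\in(0,t_1]$, and rescale the book at time $t_0$ with reference point $z_{t_0}$. By the last paragraph and Proposition 4.4, the following bounds hold with probability at least $1-2\varrho$, with $C$ depending on $t_0$ and $\varrho$:
$$v_{t_0}\le C,\qquad A^\varepsilon_{t_0}(C)\wedge B^\varepsilon_{t_0}(-C)\ge1/C,\qquad A^\varepsilon_{t_0}(-y)+B^\varepsilon_{t_0}(y)\le Cy^{-\gamma}\quad(y\ge1),$$
$$|A^\varepsilon_{t_0}(x)-A^\varepsilon_{t_0}(x')|+|B^\varepsilon_{t_0}(x)-B^\varepsilon_{t_0}(x')|\le C(|x-x'|+\delta)\qquad(|x|,|x'|\le1/\delta).$$
These conditions involve only the book at time $t_0$. By Helly's theorem, every sequence of such books with $\varepsilon\to0$ has a subsequence that satisfies Assumption 3.1. By Theorem 3.5, the laws of the processes started from such books therefore approach, uniformly, a compact set of laws of solutions with driver $\sigma W$.

We now apply the strong Markov property. Outside the exceptional event, the process on $[t_0,T]$ is tight, and its limit points are mixtures of these laws. By Proposition 4.4(b) and (c), the reference points $z_{t_0}$, $z^*$ and $\bar z$ then differ by $O_P(\delta)$. Passing to $\bar z$ is thus a shift by a tight amount.

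The difference $\bar z-z^*$ does not depend on $t_0$. Proposition 4.4(c) therefore shows that the triple is small on $[0,t_0]$, locally uniformly in $x$, when $t_0$ is small. Let $t_0\to0$ and then $\varrho\to0$. This proves relative compactness on $[0,T]$.

Every limit point is continuous, vanishes at time $0$ and has $P_T=0$. It satisfies the reflected equations on each $[s,T]$ with $s>0$, and hence on $[0,T]$ by (1.6). It satisfies (3.7), by Proposition 4.4(a) and Theorem 3.5. Finally, the increments of $X$ defined by (1.5) are those of $\sigma$ times a Brownian motion on each $[s,T]$, because the exceptional probability was arbitrary. They extend to such a process on $[0,T]$. ∎

### 5.3. Path properties

**Theorem 5.4.** *Consider case (ii) of Theorem 5.3, or case (i) with Assumption 3.1 valid for every $\gamma<3$.*

(i) *Almost surely, $P$ is Hölder continuous of every order below $3/4$, and at no $t\in(0,T)$ is it Hölder continuous of an order above $3/4$. The same holds for $A(x)$ and $B(x)$ where they are positive. In particular, neither $P$ nor the volume process is a semimartingale.*

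(ii) *For $t>0$ the function $\Phi_t$ has a unique zero $Z_t$. If $z$ is the reference point, then $(z_t-z)/\delta$ converges to $Z_t$, jointly with (1.3) and locally uniformly on $(0,T]$. Along dyadic partitions, $Z$ has quadratic variation*
$$d[Z]_t=\frac{\sigma^2\,dt}{\big(A_t(Z_t)+B_t(Z_t)\big)^2}.$$

*Proof.* (i) The constants in this proof are random. As in (3.6), equations (1.4) and (3.7) give $|P_{s,t}|\le y(t-s)+Cy^{-\gamma}$ for $y\ge1$. Optimizing over $y$ gives the Hölder exponent $\gamma/(1+\gamma)$, which tends to $3/4$ as $\gamma\to3$.

Suppose that $|P_s-P_t|\le C|s-t|^\rho$ for all $s$, with some $t\in(0,T)$ and $\rho\in(3/4,1)$. For large $y$, (1.6) gives
$$A_t(-y)\le\kappa\sup_{h\ge0}(Ch^\rho-yh)\le Cy^{-\rho/(1-\rho)}.$$
Using (1.6) and (3.7) again, we get for $y>0$ and small $h>0$
$$-C\min\big(h^\rho+yh,\ y^{-\rho/(1-\rho)}\big)\le A_{t,t+h}(-y)\le C\min\big(h^\rho,\ y^{-\gamma}\big).$$
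The same bounds hold for $B(y)$. Integrating in $y$ gives
$$|\Phi_{t,t+h}(0)|\le Ch^{2\rho-1}+Ch^{\rho(1-1/\gamma)}.$$
The reflection terms in (1.5) are $O(h^\rho)$. Taking $\gamma$ close to $3$, we find $|W_{t,t+h}|\le Ch^{\rho'}$ for some $\rho'>1/2$. Almost surely no time $t$ has this property [17].

Where $A(x)$ is positive, it differs from $-\kappa P$ by a $C^1$ function of time, and similarly for $B(x)$. Finally, a continuous semimartingale with zero quadratic variation has finite variation, and is therefore differentiable almost everywhere. We have just excluded this.

(ii) By (5.1), $\Phi_t$ is $C^1$ with derivative $-(A_t+B_t)<0$. It tends to $\mp\infty$ at $\pm\infty$. Hence $Z$ is well defined and continuous on $(0,T]$. The proof of Proposition 3.3 shows that $\phi_t(z+\delta x)/(\delta^2p(L))$ converges to $\Phi_t(x)$, so the zeros converge too.

At $Z_t$ the two integrals defining $\Phi_t$ are equal, and by (5.1) they are not both zero. Thus $A_t(Z_t)>0$ and $B_t(Z_t)>0$. Near $(t,Z_t)$ the reflection terms in (1.5) therefore vanish. There we have
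$$e^{\nu s}\Phi_s(x)=\Psi(x)+\sigma\int_0^se^{\nu r}dW_r$$
for a $C^1$ function $\Psi$ with $\Psi'=-e^{\nu s}(A_s+B_s)$. Locally $Z_s=\Psi^{-1}\big(-\sigma\int_0^se^{\nu r}dW_r\big)$, which gives the formula. ∎

### 5.4. Examples

**Example 5.5 (Santa Fe rates).** Let $\theta$ be constant, and let $\lambda$ equal a constant $\lambda_0$ on $[0,\pi\mu/(2\lambda_0)]$. Then
$$L=\frac{\pi\mu}{2\lambda_0},\qquad p(x)=\frac{\lambda_0}\mu\sin\frac{\lambda_0x}\mu,\qquad\kappa=\lambda_0,\qquad\nu=\theta,\qquad\sigma^2=\frac{4\mu^3}{3\lambda_0^2}.$$
The limit does not depend on how $\lambda$ is cut off beyond $L$. By (3.4), the time average of the spread converges to
$$2\int_0^Lxp(x)\,dx-L=\Big(2-\frac\pi2\Big)\frac{\mu}{\lambda_0}.$$

For general rates with $\nu>0$, measure time in units of $1/\nu$, prices in units of $x_0=(\sigma^2\nu/\kappa^2)^{1/4}$, and volumes in units of $\kappa x_0/\nu$. This turns (1.4) and (1.5) into the system with $\kappa=\nu=\sigma=1$. Up to units, all these models have the same limit.

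**Example 5.6 (no cancellations).** Let $\theta=0$, $\Lambda^\varepsilon(dw)=\lambda(w)\,dw$ and $T=1$. The prices for $\varepsilon=1/n$ are then those for $\varepsilon=1$, run at speed $n$. Theorem 5.3(ii) becomes a long-time limit theorem for a single book with any finite initial state:
$$n^{-3/4}\Big(\int_0^{nt}m_s\,ds-t\int_0^nm_s\,ds\Big)\Rightarrow P_t .$$

This limit has a geometric description. Let $\underline v_t$ and $\overline v_t$ be the slopes of the greatest convex minorant and the least concave majorant of $P$ on $[0,t]$. By (1.6),
$$A_t(x)=\kappa\int_0^t(x-\overline v_t(s))^+ds,\qquad \ell^a_t(x)=\kappa\int_0^t(\overline v_t(s)-x)^+ds,$$
and the bid side is expressed in the same way through $\underline v_t$. For paths that are Hölder of an order above $1/2$, all integrals in Definition 1.2 converge, and we may let $s\to0$. The conservation law then becomes
$$\frac\kappa2\int_0^t\big(\underline v_t(s)^2-\overline v_t(s)^2\big)\,ds=\sigma W_t,\qquad 0\le t\le1 .$$
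Almost surely, exactly one such path with $P_0=P_1=0$ satisfies this identity.

## Appendix A. Two auxiliary lemmas

*Proof of Lemma 2.1.* Let $S_L=1_{[0,L]}S\,1_{[0,L]}$. The operator $S_LS_L^*$ on $L^2[0,L]$ is compact, and its kernel is positive almost everywhere. By the Perron–Frobenius theorem, its top eigenvalue $\|S_L\|^2$ is simple and has an almost everywhere positive eigenfunction.

The norm $\|S_L\|$ is continuous in $L$ and tends to $0$ as $L\to0$. It is strictly increasing, because a maximizer for one length cannot be a positive eigenfunction for a greater length. Testing on constants gives
$$\|S_L\|\ge\int_0^L\lambda(w)(1-w/L)\,dw,$$
which exceeds $\mu$ for large $L$. Hence exactly one $L$ satisfies $\|S_L\|=\mu$.

Let $p$ be the corresponding eigenfunction, with integral one. The reflection $x\mapsto L-x$ conjugates $S_L$ and $S_L^*$. Therefore $q$ and $S_L^*p/\mu$ are positive top eigenfunctions of $S_L^*S_L$ with the same norm, so they agree. This is equivalent to (1.1), which also gives the stated regularity and positivity.

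Conversely, a solution of (1.1) is a non-negative eigenfunction of $S_LS_L^*$ with eigenvalue $\mu^2$. It is not orthogonal to the top eigenfunction. This proves uniqueness.

Convolution operators are compact on $L^1[0,L]$ by the Kolmogorov–Riesz criterion. The map $u\mapsto(\mu u^a+S_Lu^b,\ \mu u^b+S_L^*u^a)$ is therefore Fredholm on $L^1[0,L]^2$. An element of its kernel is bounded and satisfies $S_LS_L^*u^a=\mu^2u^a$. So the kernel is spanned by $(p,-q)$. Since $k(p,-q)=1$, the map is bounded below on $\ker k$. This proves the inequality for $u$ supported in $[0,L]$. The general case follows from $\|Sf\|_\infty\vee\|S^*f\|_\infty\le\lambda^*\|f\|_1$. ∎

*Proof of Lemma 2.2.* The drift part of the noise is negligible. The martingales $M=M^a(x),M^b(x)$ have jumps of size $\varepsilon$, at a rate of at most $C\varepsilon^{-1}(1+v_t)$, where $v_t$ is the total volume. All moments of $\sup_tv_t$ are bounded, since the arrivals form a Poisson process. The Burkholder–Rosenthal inequality gives, for $n\ge2$,
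$$\mathbb E\sup_{s\le r\le t}|M_{s,r}|^n\le C_n\big(\varepsilon(t-s+\varepsilon)\big)^{n/2}.$$
Choose $n$ with $n(\frac12-\alpha)>1$. By the Kolmogorov–Chentsov theorem, the linear interpolation of $\delta^{-2}M$ on the grid $\varepsilon\mathbb Z$ has an $\alpha$-Hölder constant that is bounded in $L^n$. The largest oscillation of $M$ within a grid cell has $n$-th moment at most $C\varepsilon^{n-1}\le C(\delta^2\varepsilon^\alpha)^n$. These two bounds give the claim. ∎
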